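\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\res}[1]{\widetilde{#1}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{On the degree of irrationality of hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This note gives lower bounds for the degree of irrationality of a very general complex hypersurface that do not decay with the dimension. If the degree is $d$ and the dimension is large, then every generically finite dominant rational map to a ruled variety has degree at least $\lfloor d/2\rfloor$. In arbitrary dimension, such a map has degree at least $d/2-2\log_2 d-3$. In particular, very general hypersurfaces of degree at least $4$ and large dimension are not ruled. The proof degenerates the hypersurface to a family of diagonal hypersurfaces, and then reduces the generic member of that family modulo each prime dividing its degree.
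\end{abstract}

\noindent Let $X$ be a complex variety of dimension $n\geq 1$. Its {\em degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. We will also use the least degree $\rho(X)$ of a dominant rational map $X\dashrightarrow Z\times\PP^1$, where $Z$ runs over all varieties of dimension $n-1$. Thus $\rho(X)=1$ exactly when $X$ is ruled. One has
\[ \covgon(X)\leq \rho(X)\leq \irr(X), \]
where the {\em covering gonality} $\covgon(X)$ is the least gonality of a curve through a general point of $X$.

Suppose now that $X\subset\PP^{n+1}$ is a very general hypersurface of degree $d\geq 2$. Projection from a point of $X$ gives $\irr(X)\leq d-1$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU} proved that equality holds for $d\geq 2n+1$. They also proved that $\covgon(X)\geq d-n$. Both results depend on the positivity of the canonical bundle.

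In the Fano range $d\leq n+1$, the covering gonality is $1$ and other methods are needed. Koll\'ar \cite{Ko} used reduction to positive characteristic to show that $X$ is not ruled for $d\geq 2\lceil (n+3)/3\rceil$, and is not birational to a conic bundle for $d\geq 3\lceil (n+3)/4\rceil$. Chen and Stapleton \cite{CS} extended his method and obtained $\irr(X)\geq \sqrt{n+2}/4$ for $d\geq n+1-\sqrt{n+2}/4$.

Much smaller degrees are accessible if one asks only about rationality. After work of Totaro \cite{T2} and Schreieder \cite{Sch}, Hotchkiss \cite{H} recently proved that $X$ is stably irrational for $d\geq 5$, whatever its dimension. B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} then treated quartics of arbitrarily large dimension. These theorems give $\irr(X)\geq 2$. However, stable irrationality gives no larger bound, and it does not prevent $X$ from being ruled.

This leaves the problem of whether hypersurfaces of a fixed degree become ruled, or at least acquire maps of small degree to projective space, as their dimension grows. We show that they do not.

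\begin{Thm}\label{main}
Let $X\subset\PP^{n+1}_{\CC}$ be a very general hypersurface of degree $d$, and let $m\geq 2$ be an integer. Then $\irr(X)\geq\rho(X)\geq m$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item\label{odd} $d\geq 2m+1$ and $n\geq m+2\lceil\log_2 m\rceil+4$;
\item\label{even} $d\geq 2m$ and $n\geq (3m+6)(3m+7)-m$.
\end{enumerate}
\end{Thm}

\noindent Here it is enough that $X$ have an equation whose coefficients are algebraically independent over $\QQ$. For fixed $d$ and all large $n$, the theorem gives
\[ \lfloor d/2\rfloor\leq \irr(X)\leq d-1 . \]
Together with \cite{BDELU}, it gives $\irr(X)\geq d/2-2\log_2 d-3$ for every $n$ (Corollary \ref{uniform}).

The case $m=2$ says that $X$ is not ruled if $d\geq 5$ and $n\geq 8$, or if $d=4$ and $n\geq 154$. With Koll\'ar's theorem, this settles the question of ruledness for all but finitely many pairs $(d,n)$ with $d\geq 4$. The case $m=3$ shows that $X$ is not birational to a conic bundle if $d\geq 7$ and $n\geq 11$, or if $d=6$ and $n\geq 237$. We prove nothing about cubics.

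The proof consists of two specializations. The first takes place in characteristic zero. We let $X$ acquire multiplicity $m$ along a subvariety $S$ that is cut out by quadrics and has covering gonality at least $m$. One component of the resulting limit is fibered over $S$ in diagonal hypersurfaces of degree $m$. If this component has a map of degree less than $m$ to a ruled variety, then the preimages of the rulings are contracted in $S$. To exclude this, we reduce the generic fiber at a $p$-adic valuation of $\CC(S)$, for each prime $p$ dividing $m$. The residue field is imperfect and the reduction is geometrically non-reduced. This forces the relevant degree to be divisible by the $p$-part of $m$.

Several of the ingredients are known. For a single equation, our first degeneration is the one of Mori \cite{Mo} that is used in \cite{Ko}. Ruledness specializes by a theorem of Matsusaka \cite{Ma}, and the corresponding statement for $\rho$ is due to Chen and Stapleton \cite{CS}. The idea of detecting a $p$-primary property of a complex function field by reduction modulo $p$ appears in \cite{Ko} and in the work of Bloch and Esnault \cite{BE}. Our argument in characteristic $p$ is an elementary case of the incompressibility of quasilinear hypersurfaces, studied by Totaro \cite{T1} and Scully \cite{Sc}. We do not use the results of \cite{H} or \cite{BBPZ}.

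The following question remains, and our construction does not reach it (see Remark \ref{secant}).

\begin{Ques}
Does a very general hypersurface of degree $d\geq 4$ have degree of irrationality $d-1$ in every dimension?
\end{Ques}

\noindent Section 1 collects the facts about valuations and covering gonality that we need. Section 2 carries out the two specializations in a general setting. Section 3 applies them to prove Theorem \ref{main}\ref{odd}. Section 4 uses the syzygies of a Segre variety to lower the degree by one, which proves Theorem \ref{main}\ref{even}.

\subsection*{Notation}
Varieties are integral. Valuations are Krull valuations and need not be discrete. The residue field of a valued field $F$ is written $\res{F}$, and the residue of an element $a$ of the valuation ring is written $\res{a}$. Subfields carry the restricted valuation. The {\em Gauss extension} of a valuation to a rational function field $F(\tau_1,\dots,\tau_e)$ assigns to a polynomial the least value of its coefficients. Its residue field is $\res{F}(\tau_1,\dots,\tau_e)$. If $F$ has characteristic $p$, then $F^p$ is its subfield of $p$-th powers.

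\section{Preliminaries}

\begin{Def}
Let $F$ be a finitely generated field of positive transcendence degree over an algebraically closed field $k$. We let $\rho(F)$ be the minimum of the degrees $[F:L(\tau)]$, where $k\subset L\subset F$ is a subfield and $\tau\in F$ is transcendental over $L$.
\end{Def}

\noindent Thus $\rho(X)=\rho(\CC(X))$. The behavior of $\rho$ under specialization follows from the ruled residue theorem.

\begin{Thm}[Ohm, \cite{O}]\label{ohm}
Let $F=L(\tau)$ be a simple transcendental extension, endowed with a valuation. If $\res{F}$ is not algebraic over $\res{L}$, then $\res{F}$ is a simple transcendental extension of a finite extension of $\res{L}$.
\end{Thm}

\noindent The next statement is the valuation-theoretic form of the specialization theorems of \cite{Ma} and \cite{CS}.

\begin{Cor}\label{special}
Let $F$ be finitely generated of transcendence degree $n\geq 1$ over an algebraically closed field $k$. Suppose that $F$ has a valuation for which $\res{F}$ is finitely generated of transcendence degree $n$ over $\res{k}$. Then $\rho(F)\geq\rho(\res{F})$.
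\end{Cor}
\begin{proof}
Choose $F'=L(\tau)\subset F$ with $[F:F']=\rho(F)$. Then $[\res{F}:\res{F'}]\leq\rho(F)$, so $\res{F'}$ has transcendence degree $n$ over $\res{k}$. On the other hand,
\[ \trdeg(\res{L}/\res{k})\leq\trdeg(L/k)=n-1 . \]
By Theorem \ref{ohm}, the field $\res{F'}$ is a simple transcendental extension of a field containing $\res{k}$.
\end{proof}

\noindent Our valuations will come from the following standard construction.

\begin{Lem}\label{gauss}
Let $k$ be an algebraically closed valued field with valuation ring $R$, and let $f_1,\dots,f_c\in R[z_1,\dots,z_e]$. Suppose that:
\begin{enumerate}[label=(\roman*)]
\item the $k$-scheme defined by the $f_i$ is an open subscheme of a variety $V$;
\item the $\res{k}$-scheme defined by their reductions has an irreducible component $V_0$ at whose generic point the Jacobian matrix has rank $c$.
\end{enumerate}
Then the valuation of $k$ extends to a valuation of $k(V)$ with residue field $\res{k}(V_0)$. The residue of a polynomial with coefficients in $R$ is the restriction to $V_0$ of its reduction.
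\end{Lem}
\begin{proof}
The $R$-scheme defined by the $f_i$ is smooth of relative dimension $e-c$ at the generic point $\eta$ of $V_0$. A neighborhood of $\eta$ is therefore \'etale over $\Aff^{e-c}_R$, and $\eta$ maps to the generic point of the closed fiber. The local ring of $\Aff^{e-c}_R$ at that point is the ring of the Gauss extension. The localization of an \'etale algebra over a valuation ring, at a prime lying over the maximal ideal, is again a valuation ring \cite[Tag 0ASJ]{St}. Hence the local ring at $\eta$ is a valuation ring dominating $R$. Its fraction field is $k(V)$ and its residue field is $\res{k}(V_0)$.
\end{proof}

\begin{Lem}\label{local}
Let $F$ be a valued field of characteristic zero, let $F'/F$ be a finite extension, and let $q$ be an integer. Suppose that every extension of the valuation to $F'$ has residue degree divisible by $q$. Then $q$ divides $[F':F]$.
\end{Lem}
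\begin{proof}
The degree $[F':F]$ is the sum, over the extensions $w$ of the valuation, of the degrees $n_w$ of the corresponding extensions of henselizations. By Ostrowski's lemma, $n_w$ is a multiple of the residue degree of $w$. See \cite[\S\S 17, 20]{E}.
\end{proof}

\noindent We will also use Mac Lane's criterion for a separable extension $F'/F$ of fields of characteristic $p$, not necessarily algebraic. It says that elements of $F$ which are linearly independent over $F^p$ remain linearly independent over $F'^{\,p}$.

Finally, we need the following bound in characteristic zero.

\begin{Thm}[\cite{BDELU}, Theorem 1.10]\label{gonality}
Let $S$ be a smooth complex projective variety of positive dimension. Suppose that $\omega_S\cong\OO_S(e)$, where $\OO_S(1)$ is very ample and $e\geq 0$. Then $\covgon(S)\geq e+2$.
\end{Thm}

\section{Main strategy}

\subsection{Diagonal hypersurfaces and their reductions}

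\begin{Not}\label{setup}
Fix integers $m\geq 2$ and $r\geq 2$. Let $S$ be a smooth complex projective variety of positive dimension, with function field $K$. Given $a_0,\dots,a_r\in K$, put
\[ P=a_0+a_1W_1^m+\dots+a_rW_r^m\in K[W_1,\dots,W_r]. \]
\end{Not}

\noindent Throughout this section we impose the following condition on the coefficients.

\begin{Ass}\label{ass}
For each prime $p$ dividing $m$, the field $K$ has a valuation $v_p$ of residue characteristic $p$ for which $a_0,\dots,a_r$ are units. Moreover, there is a subfield $\kappa\subset\res{K}$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\res{K}=\kappa(\res{a}_0)$, and $\res{a}_0$ is transcendental over $\kappa$;
\item $\res{a}_1,\dots,\res{a}_r$ lie in $\kappa$ and are linearly independent over $\kappa^p$.
\end{enumerate}
\end{Ass}

\begin{Lem}\label{residue}
The polynomial $P$ is irreducible. Let $M$ be the fraction field of $K[W_1,\dots,W_r]/(P)$. For each prime $p$ dividing $m$, the valuation $v_p$ extends to $M$ in such a way that the $W_j$ lie in the valuation ring, their residues are algebraically independent over $\kappa$, and
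\[ \res{M}=\kappa(\res{W}_1,\dots,\res{W}_r). \]
\end{Lem}
\begin{proof}
Give $K'=K(W_2,\dots,W_r)$ the Gauss extension of $v_p$. As a polynomial in $W_1$, the polynomial $P$ has coefficients in the valuation ring of $K'$, and its leading coefficient is a unit. Its reduction $\res{P}$ is monic of degree one in $\res{a}_0$, so it is irreducible in the polynomial ring $\kappa[\res{a}_0,W_1,\dots,W_r]$. By Gauss's lemma, it is irreducible in $\res{K'}[W_1]$. Hence $P$ is irreducible in $K'[W_1]$. It is then irreducible in $K[W_1,\dots,W_r]$, because its leading coefficient in $W_1$ lies in $K^*$.

Now $[M:K']=m$. For any extension of the valuation to $M$, the element $W_1$ lies in the valuation ring, and its residue generates an extension of $\res{K'}$ of degree $m$. This extension must be all of $\res{M}$. Thus $\res{M}$ is the fraction field of
\[ \kappa[\res{a}_0,W_1,\dots,W_r]/(\res{P})\cong\kappa[W_1,\dots,W_r]. \qedhere \]
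\end{proof}

\noindent The next lemma is the heart of the argument. It deals with rulings that lie in the fibers over $S$.

\begin{Lem}\label{vertical}
Let $K\subset L\subset M$ be a subfield, and let $\tau\in M$ be transcendental over $L$. If $M$ is finite over $L(\tau)$, then $m$ divides $[M:L(\tau)]$.
\end{Lem}
\begin{proof}
Fix a prime $p$ dividing $m$, and let $q$ be the largest power of $p$ that divides $m$. It suffices to show that $q$ divides $[M:L(\tau)]$. Give $M$ the valuation of Lemma \ref{residue}, and restrict it to $L$.

We first show that
\begin{equation}\label{indep}
\res{a}_0,\res{a}_1,\dots,\res{a}_r\ \text{ are linearly independent over }\res{L}^p .
\end{equation}
The extension $\res{M}/\kappa$ is purely transcendental, so $\res{a}_1,\dots,\res{a}_r$ are linearly independent over $\res{M}^p$ by Mac Lane's criterion. If (\ref{indep}) fails, there is therefore a relation
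\[ \res{a}_0+\lambda_1^p\,\res{a}_1+\dots+\lambda_r^p\,\res{a}_r=0,\qquad \lambda_j\in\res{L}. \]
Subtracting the relation $\res{P}=0$ gives
\[ \sum_{j=1}^r\bigl(\lambda_j-\res{W}_j^{\,m/p}\bigr)^p\,\res{a}_j=0 . \]
Hence $\res{W}_j^{\,m/p}=\lambda_j\in\res{L}$ for every $j$, and so $\res{M}$ is algebraic over $\res{L}$. This is impossible, since
\[ \trdeg(\res{L}/\res{K})\leq\trdeg(L/K)=r-2,\qquad \trdeg(\res{M}/\res{K})=r-1 . \]
This proves (\ref{indep}).

We now keep the valuation on $L$ and discard the one on $M$. Give $L(\tau)$ the Gauss extension. Let $w$ be any extension of it to $M$, with residue field $M_w$. Divide the vector $(1,W_1,\dots,W_r)$ by an entry of least value and take residues. Since $P=0$ in $M$, we obtain $\xi_0,\dots,\xi_r\in M_w$, not all zero, such that
\begin{equation}\label{point}
\res{a}_0\,\xi_0^m+\res{a}_1\,\xi_1^m+\dots+\res{a}_r\,\xi_r^m=0 .
\end{equation}
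Let $\Lambda$ be the separable closure of $\res{L}(\tau)$ in $M_w$, and write $[M_w:\Lambda]=p^e$.

Suppose that $p^e<q$. Then $p^e$ divides $m/p$, so $\xi_j^{m/p}\in\Lambda$ for all $j$. Thus (\ref{point}) is a non-trivial linear relation among the $\res{a}_j$ with coefficients in $\Lambda^p$. But $\Lambda/\res{L}$ is separable, so this contradicts (\ref{indep}) and Mac Lane's criterion.

It follows that $q$ divides $p^e$, and hence divides the residue degree of $w$. Since $w$ was arbitrary, Lemma \ref{local} shows that $q$ divides $[M:L(\tau)]$.
\end{proof}

\begin{Cor}\label{bundle}
If $\covgon(S)\geq m$, then $\rho(M)\geq m$.
\end{Cor}
\begin{proof}
Suppose that $[M:L(\tau)]<m$, where $\CC\subset L\subset M$ and $\tau$ is transcendental over $L$. We may replace $L$ by its algebraic closure in $M$. Then $L\subset M$ is the extension of function fields of a smooth projective family of connected curves $\mathcal{C}\to T$. The function $\tau$ shows that a general fiber has gonality less than $m$.

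The inclusion $K\subset M$ gives a dominant rational map $\mathcal{C}\dashrightarrow S$. The image of a curve under a non-constant map has gonality at most that of the curve itself. Since $\covgon(S)\geq m$, the map must therefore be constant on a general fiber of $\mathcal{C}\to T$. This means that $K\subset L$. Now Lemma \ref{vertical} shows that $m$ divides $[M:L(\tau)]$, a contradiction.
\end{proof}

\subsection{Degenerations of hypersurfaces}

\noindent We next give a way to realize $M$ as a residue field of the function field of a very general hypersurface. Write $z=(z_1,\dots,z_N)$ for the coordinates on $\Aff^N$.

\begin{Lem}\label{degen}
Let $E_1,\dots,E_r\in\CC[z]$ define a smooth subscheme of $\Aff^N$ of codimension $r$ which is a dense open subset of $S$, and suppose that $\covgon(S)\geq m$. Let $a_0,\dots,a_r\in\CC[z]$ be polynomials whose images in $K$ satisfy Assumption \ref{ass}. Suppose that there are positive integers $b_1,\dots,b_r,B$ and a polynomial $f\in\CC[t,z]$, of degree at most $d$ in $z$, such that
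\begin{equation}\label{congruence}
f\equiv t^B\Bigl(a_0+\sum_{j=1}^r a_jW_j^m\Bigr)
\end{equation}
modulo the ideal $(t^{B+1},\,E_1-t^{b_1}W_1,\,\dots,\,E_r-t^{b_r}W_r)$ of $\CC[t,z,W]$. Then $\rho(X)\geq m$ for every hypersurface $X\subset\PP^N_{\CC}$ of degree $d$ whose coefficients are algebraically independent over $\QQ$.
\end{Lem}
\begin{proof}
Let $k$ be an algebraic closure of $\CC(t)$, with an extension of the $t$-adic valuation. Its residue field is $\CC$. Choose $H\in\CC[z]$ of degree $d$ whose coefficients, one for each monomial of degree at most $d$, are algebraically independent over the subfield of $\CC$ generated by the coefficients of $f$. Put
\[ F=f+t^{B+1}H\in k[z]. \]
The coefficients of $F$ are algebraically independent over $\QQ$. Let $X'\subset\PP^N_k$ be the hypersurface defined by the homogenization of $F$.

The fields $\CC$ and $k$ are algebraically closed and have the cardinality of the continuum. So there is an isomorphism $\CC\cong k$ that takes the coefficients of $X$ to those of $F$. In particular, $X'$ is a variety and $\rho(X)=\rho(k(X'))$.

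By (\ref{congruence}), there is $\Psi\in\CC[t,z,W]$ such that $f\equiv t^B(P+t\Psi)$ modulo the polynomials $E_j-t^{b_j}W_j$. Consider the following $r+1$ equations in the variables $z$ and $W$:
\[ E_j-t^{b_j}W_j=0\quad(1\leq j\leq r),\qquad P+t(\Psi+H)=0 . \]
Over $k$, the first $r$ equations eliminate the $W_j$, and the last becomes $t^{-B}F=0$. So they define an open subscheme of $X'$.

Their reductions are $E_1=\dots=E_r=P=0$. These define a scheme with a component whose function field is $M$. At the generic point of this component, the matrix $(\partial E_j/\partial z_i)$ has rank $r$, the $E_j$ do not involve $W_1$, and
\[ \partial P/\partial W_1=m\,a_1W_1^{m-1}\neq 0 . \]
Hence the Jacobian matrix has rank $r+1$ there.

By Lemma \ref{gauss}, the field $k(X')$ has a valuation with residue field $M$. Moreover,
\[ \trdeg(M/\CC)=(N-r)+(r-1)=\dim X' . \]
Corollaries \ref{special} and \ref{bundle} now give $\rho(k(X'))\geq\rho(M)\geq m$.
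\end{proof}

\section{Application to the degree of irrationality}

\noindent It remains to find data as in Lemma \ref{degen}. We take for $S$ an intersection of quadrics with integer coefficients. It will be smooth over $\CC$, while modulo $m$ its affine part will be the graph of a collection of monomials.

\begin{proof}[Proof of Theorem \ref{main}\ref{odd}]
Put
\[ N=n+1,\qquad s=\Bigl\lfloor\frac{n+2-m}{2}\Bigr\rfloor,\qquad r=N-s . \]
Then $r$ is either $s+m-1$ or $s+m$. The hypothesis on $n$ gives $s\geq\lceil\log_2 m\rceil+3$. Hence $m\leq 2^{s-3}$ and $s\leq 3\cdot 2^{s-3}$, so that $r\leq 2^{s-1}$.

Write $x_1,\dots,x_s,y_1,\dots,y_r$ for the coordinates on $\Aff^N$. List the $2^{s-1}$ squarefree monomials in $x_1,\dots,x_{s-1}$ in order of non-decreasing degree, and let $\mu_1=1,\mu_2,\dots,\mu_r$ be the first $r$ of them. For $j\geq 2$, we can write $\mu_j=x_{i(j)}\mu_{j'}$ with $j'<j$. Set
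\[ E_1^0=y_1-1,\qquad E_j^0=y_j-x_{i(j)}\,y_{j'}\quad(2\leq j\leq r). \]
Over any field, these polynomials define the graph $y_j=\mu_j(x)$ over $\Aff^s$, and their Jacobian matrix has rank $r$ everywhere.

A congruence class modulo $m$ in a lattice is Zariski dense in the associated complex vector space. By Bertini's theorem, we can therefore choose $E_1,\dots,E_r\in\ZZ[x,y]$ of degree $2$ such that $E_j\equiv E_j^0\pmod m$ and such that their homogenizations define a smooth complete intersection $S\subset\PP^N_{\CC}$. It has dimension $s\geq 1$, so it is connected. We have
\[ \omega_S\cong\OO_S(2r-N-1)=\OO_S(r-s-1),\qquad r-s-1\geq m-2 . \]
Thus $\covgon(S)\geq m$ by Theorem \ref{gonality}.

Take $a_0=x_s$, and $a_j=y_j$ for $1\leq j\leq r$. Let $p$ be a prime dividing $m$. Extend the $p$-adic valuation of $\QQ$ to $\CC$, and let $k_p$ be the residue field. By Lemma \ref{gauss}, this valuation extends to $K=\CC(S)$ with residue field $k_p(x_1,\dots,x_s)$. The residues of the coefficients are $\res{a}_0=x_s$ and $\res{a}_j=\mu_j$. Let $\kappa=k_p(x_1,\dots,x_{s-1})$. Monomials whose exponent vectors are distinct modulo $p$ are linearly independent over $\kappa^p$. This applies to the $\mu_j$, so Assumption \ref{ass} holds.

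Finally, let
\[ f=y_1E_1^m+\dots+y_rE_r^m+t^m x_s . \]
It has degree at most $2m+1\leq d$ in $(x,y)$. It satisfies (\ref{congruence}) with $b_1=\dots=b_r=1$ and $B=m$. Lemma \ref{degen} gives $\rho(X)\geq m$.
\end{proof}

\begin{Cor}\label{uniform}
For every $n\geq 1$, a very general hypersurface $X\subset\PP^{n+1}_{\CC}$ of degree $d$ satisfies
\[ \irr(X)\geq\rho(X)\geq \frac d2-2\log_2 d-3 . \]
\end{Cor}
\begin{proof}
The bound is trivial for $d\leq 4$. For $d\geq 5$, put $m=\lfloor (d-1)/2\rfloor$. If $n\geq m+2\lceil\log_2 m\rceil+4$, then $\rho(X)\geq m\geq d/2-1$ by Theorem \ref{main}\ref{odd}.

Otherwise we use the bound $\rho(X)\geq d-n$. It follows from Theorem \ref{gonality} when $d\geq n+2$, and is trivial when $d\leq n+1$. Since $m<d/2$ and $\lceil\log_2 m\rceil<\log_2 d$, we get
\[ \rho(X)\geq d-m-2\lceil\log_2 m\rceil-3\geq \frac d2-2\log_2 d-3 . \qedhere \]
\end{proof}

\begin{Rem}\label{secant}
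The factor $2$ in the degree comes from the secant lines of $S$. If a hypersurface of degree less than $2m$ has multiplicity $m$ along $S$, then it contains all of these lines. When $S$ is not linear, they give rational points on the generic fiber of the projectivized normal cone along $S$. In the proof above, that fiber is the diagonal hypersurface $\sum_{j\geq 1}a_jW_j^m=0$, and Assumption \ref{ass} prevents it from having a rational point.
\end{Rem}

\section{A refinement in even degree}

\noindent To reach degree $2m$, and in particular quartics, we can no longer multiply $E_j^m$ by a linear form. Instead, we use products $D^{m-1}D'$, where $D$ and $D'$ are quadrics that are both multiples of $E_j$ to leading order in $t$. The $2\times 2$ minors of a matrix have this property, provided that the weights $b_j$ are chosen suitably.

\begin{Not}
Fix an integer $g\geq 1$. Let $(z_{kl})_{0\leq k,l\leq g}$ be a matrix whose entries are independent variables, except that $z_{00}=1$. Put
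\[ x_k=z_{k0},\qquad y_l=z_{0l},\qquad E_{kl}=z_{kl}-x_ky_l . \]
Thus $x_0=y_0=1$, and $E_{kl}=0$ if $k=0$ or $l=0$. The remaining $E_{kl}$ define an affine chart of the Segre variety $\PP^g\times\PP^g$. For $1\leq k,l\leq g$, put $b_{kl}=2g+1-k-l$, and let $I$ be the ideal generated by the polynomials $E_{kl}-t^{b_{kl}}W_{kl}$. For $i<k$ and $j<l$, put
\[ D_{kl}(i,j)=z_{ij}z_{kl}-z_{il}z_{kj}. \]
\end{Not}

\begin{Lem}\label{minor}
We have $D_{kl}(i,j)\equiv t^{b_{kl}}z_{ij}W_{kl}$ modulo $I+(t^{b_{kl}+1})$.
\end{Lem}
\begin{proof}
Expanding both sides shows that
\[ D_{kl}(i,j)=z_{ij}E_{kl}+x_ky_l\,E_{ij}-z_{il}\,E_{kj}-x_ky_j\,E_{il}. \]
Each of $E_{ij}$, $E_{kj}$ and $E_{il}$ is either zero or has weight greater than $b_{kl}$, because the sum of its indices is less than $k+l$.
\end{proof}

\noindent We now choose the minors so that the resulting coefficients are independent but involve few variables. Define pairs $(\alpha_k,\beta_k)$ for $k\geq 1$ by the list
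\[ (0,0),\ (0,1),\ (0,2),\ (1,2),\ (0,3),\ (1,3),\ (2,3),\ \dots \]
After $(0,0)$, the list contains each pair with $0\leq\alpha<\beta$ once, in order of non-decreasing $\beta$. Note that $\alpha_k\leq\beta_k<k$. Note also that $\beta_k\leq h$ whenever $k\leq 1+h(h+1)/2$.

\begin{Lem}\label{classes}
Suppose that $h\leq g\leq h(h+1)/2$. For $1\leq k,l\leq g+1$, put
\[ a_{kl}=z_{\alpha_k\alpha_l}^{\,m-1}\,z_{\beta_k\beta_l}. \]
On the Segre variety, the $a_{kl}$ are monomials in $x_1,\dots,x_h,y_1,\dots,y_h$. Their exponent vectors are distinct modulo every prime $p$ dividing $m$.
\end{Lem}
\begin{proof}
On the Segre variety,
\[ a_{kl}=(x_{\alpha_k}y_{\alpha_l})^m\cdot\frac{x_{\beta_k}}{x_{\alpha_k}}\cdot\frac{y_{\beta_l}}{y_{\alpha_l}}, \]
and all of the indices on the right are at most $h$. Consider the set of $i\geq 1$ for which the exponent of $x_i$ is not divisible by $p$. It is empty if $k=1$, and it is $\{\alpha_k,\beta_k\}\setminus\{0\}$ otherwise. So it determines $k$. In the same way, the exponents of the $y_i$ modulo $p$ determine $l$.
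\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\ref{even}]
By the hypothesis on $n$, we can write
\[ n=g(g+1)-m+e,\qquad g\geq 3m+6,\qquad 0\leq e\leq 2g+1 . \]
Put $h=\lfloor (g-m)/2\rfloor$ and $c=g+m-1$. Then $h\geq m+3\geq 5$, and so
\[ g\leq 2h+m+1\leq 3h\leq h(h+1)/2 . \]
Thus Lemma \ref{classes} applies. The variables $x_i,y_i$ with $h<i\leq g$ do not occur in the monomials of that lemma. Their number is $2(g-h)\geq g+m=c+1$. Choose $c+1$ of them, and call them $\ell^0_1,\dots,\ell^0_c$ and $a_0$.

As in Section 3, Bertini's theorem provides affine linear forms $\ell_1,\dots,\ell_c$ in the $z_{kl}$, with integer coefficients, such that $\ell_i\equiv\ell_i^0\pmod m$ and such that the corresponding hyperplanes meet $\PP^g\times\PP^g$ transversally. Let $S$ be the intersection. It is smooth of dimension $g-m+1\geq 1$. It is connected, being a positive-dimensional complete intersection of ample divisors. We have
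\[ \omega_S\cong\OO_S(c-g-1)=\OO_S(m-2), \]
so $\covgon(S)\geq m$ by Theorem \ref{gonality}.

There are $2g+1$ pairs $(k,l)$ of positive integers with $\max(k,l)=g+1$. Choose a set $J$ of $e$ such pairs, and introduce a new variable $u_{kl}$ for each $(k,l)\in J$. For these pairs, put $E_{kl}=u_{kl}$ and $b_{kl}=1$.

Let $A$ be the subspace $\ell_1=\dots=\ell_c=0$ of the affine space with coordinates $z_{kl}$ and $u_{kl}$. It is an affine space of dimension
\[ (g+1)^2-1-c+e=n+1 . \]
The $r=g^2+e$ polynomials $E_{kl}$, for $1\leq k,l\leq g$ or $(k,l)\in J$, define a smooth subscheme of $A$ of codimension $r$. This subscheme is an open subset of $S$.

We check Assumption \ref{ass} for $a_0$ and the $r$ corresponding coefficients $a_{kl}$. Substituting $z_{kl}=x_ky_l$ identifies this open subset of $S$ with the subscheme $\ell_1=\dots=\ell_c=0$ of $\Aff^{2g}$. Let $p$ be a prime dividing $m$, and let $k_p$ be as in Section 3. Modulo $p$, these equations define the coordinate subspace $\ell_1^0=\dots=\ell_c^0=0$. By Lemma \ref{gauss}, the field $\CC(S)$ has a valuation whose residue field is the rational function field over $k_p$ in the other $2g-c$ coordinates. These coordinates include $a_0$ and $x_1,\dots,x_h,y_1,\dots,y_h$. Let $\kappa$ be the field generated over $k_p$ by all of these $2g-c$ coordinates except $a_0$. By Lemma \ref{classes}, the residues of the $a_{kl}$ lie in $\kappa$ and are linearly independent over $\kappa^p$. So the assumption holds.

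Finally, put $B=2gm$, so that $B\geq m\,b_{kl}$ for all $k$ and $l$. Let $f$ be the restriction to $A$ of
\[ t^Ba_0+\sum_{1\leq k,l\leq g}t^{B-mb_{kl}}\,D_{kl}(\alpha_k,\alpha_l)^{m-1}D_{kl}(\beta_k,\beta_l)+\sum_{(k,l)\in J}t^{B-m}\,a_{kl}\,u_{kl}^m . \]
The minors are defined because $\alpha_k\leq\beta_k<k$. Every term has degree at most $2m\leq d$ in the coordinates of $A$. By Lemma \ref{minor}, the term indexed by $(k,l)$ in the first sum is congruent to $t^Ba_{kl}W_{kl}^m$ modulo $I+(t^{B+1})$. The term indexed by $(k,l)\in J$ becomes $t^Ba_{kl}W_{kl}^m$ when $u_{kl}$ is replaced by $tW_{kl}$. Thus $f$ satisfies (\ref{congruence}), and Lemma \ref{degen} gives $\rho(X)\geq m$.
\end{proof}

\noindent We end with the consequence for fibrations that was mentioned in the introduction.

\begin{Cor}
Let $X$ and $m$ be as in either case of Theorem \ref{main}. If $m\geq 3$, then $X$ is not birational to a conic bundle. If $X$ is birational to the total space of a family of curves of genus $\gamma\geq 2$, then $2\gamma-2\geq m$.
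\end{Cor}
\begin{proof}
Let $L$ be the function field of the base, and let $C$ be the generic fiber, which we may take to be smooth and projective. A pencil in the anticanonical system of a conic gives a map $C\to\PP^1_L$ of degree at most $2$. A pencil in the canonical system of a curve of genus $\gamma\geq 2$ gives one of degree at most $2\gamma-2$. In either case, the degree of this map is at least $\rho(X)\geq m$.
\end{proof}

\end{document}
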